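\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remstar}{Remark}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\nf}{\mathsf w}

\title{Rapid decay and multiplier-bounded approximate identities for non-exact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finitely generated group which has the rapid decay property and contains an isometric copy of an expander family. In particular, rapid decay does not imply exactness. The same estimates yield a second finitely generated non-exact group, whose Fourier algebra has an approximate identity of multiplier norm at most one. Its reduced $C^*$-algebra therefore has the metric approximation property without being exact. The main new ingredient is a Haagerup inequality that holds uniformly on a sequence of labelled expanders.
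\end{abstract}

\section{Introduction}
Haagerup \cite{Haa} bounded the operator norm of a function on a sphere of a free group by its $\ell^2$-norm, and deduced that the reduced $C^*$-algebra has the metric approximation property. Inequalities of this kind define the rapid decay property, which has since been proved for many groups: see \cite{Jol,Cha,AD,Sap}. Brodzki and Niblo \cite{BN} extended Haagerup's deduction to groups with rapid decay for a conditionally negative length function.

The \emph{completely} bounded approximation property, and even the weaker approximation property of Haagerup and Kraus, force a group to be exact (see \cite{HK,Ver}). This article asks whether rapid decay, or the metric approximation property of the reduced $C^*$-algebra, does the same. Non-exact groups were constructed by Gromov \cite{Gro} and Osajda \cite{Osa}, but we know of no earlier example with either property. We answer both questions negatively.

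Our approach has points in common with the work of Choi, Ghahramani and Zhang \cite{CGZ}. They study approximate identities that are bounded only in the multiplier norm, and in \cite[\S4]{CGZ} they use rapid decay to turn a question about Fourier algebra norms into $\ell^2$-estimates on spheres. There the estimates obstruct an approximation. Here we prove such estimates uniformly over a family of groups, and use them to carry a multiplier-bounded approximate identity to a non-exact limit.

\subsection*{Overview of contents}
Section~\ref{s:prelim} fixes notation and states the results we quote.

The closest earlier result is the theorem of Arzhantseva and Dru\c tu \cite{AD} that classical $C'(1/10)$ small cancellation groups have rapid decay. Their relators are cycles. When the relators are expanders a further difficulty appears: a short word can be read at unboundedly many places in one expander, and the resulting operator on that finite graph must already obey a Haagerup inequality. In Section~\ref{s:label} we construct labellings for which it does. The use of the local lemma to label graphs is due to Osajda \cite{Osa}. The additional conditions, and the inequality they imply, are new.

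Section~\ref{s:tri} describes geodesic triangles in the associated groups, using the curvature count of Strebel \cite{Str}. In Section~\ref{s:RD} we combine this with the inequality of Section~\ref{s:label}, in a variant of the centroid method of \cite{AD,Sap}, to obtain a non-exact group with rapid decay (Theorem~\ref{t:RD}).

Finally, Section~\ref{s:MAP} gives a non-exact group whose Fourier algebra has an approximate identity of multiplier norm at most one (Theorem~\ref{t:MAP}). It uses walls in homology covers, an idea from \cite{Wis,AGS,AO,Osa}. The two groups are different, and we do not know whether one non-exact group can have both properties.

\section{Preliminaries}\label{s:prelim}
\subsection{Definitions and notation}
Let $G$ be a group with a finite generating set $S$. We write $|x|$ for word length, $\lambda$ for the left regular representation, and $A(G)$ for the Fourier algebra. The group has \emph{rapid decay} if there are constants $C,s$ such that
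\[ \norm{\lambda(f)}\le C(1+L)^s\norm{f}_2 \]
whenever $f$ is supported in the ball of radius $L$. It is \emph{exact} if $C_r^*(G)$ is exact. A Banach space has the \emph{metric approximation property} if its identity map is a pointwise limit of finite rank contractions.

The \emph{multiplier norm} $\norm{\varphi}_M$ of a function $\varphi$ on $G$ is the norm of $u\mapsto\varphi u$ on $A(G)$. It equals the norm of $\lambda(f)\mapsto\lambda(\varphi f)$ on $C_r^*(G)$, and on $VN(G)$. If $\varphi$ is positive definite then $\norm{\varphi}_M=\varphi(1)$. See \cite{dCH} for these facts.

A \emph{labelled graph} has oriented edges, each labelled by an element of $S$, so that every path reads a word in $S\cup S^{-1}$. All our labellings are \emph{reduced}: non-backtracking paths read reduced words. Thus a path is determined by its initial vertex and its label.

For a labelled graph $\Gamma$, let $G(\Gamma)$ be the group generated by $S$ whose relations are the labels of the closed paths of $\Gamma$. A \emph{piece} is a non-backtracking path of $\Gamma$ whose label can be read from two vertices that are not related by a label-preserving automorphism of $\Gamma$. The graph satisfies $Gr'(1/6)$ if every piece contained in a simple closed path $\gamma$ has length less than $|\gamma|/6$.

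\subsection{Basics}
\begin{thm}[Haagerup \cite{Haa}]\label{t:Haa}
If $f$ is a function on a free group, supported on the reduced words of length $\ell$, then $\norm{\lambda(f)}\le(\ell+1)\norm{f}_2$.
\end{thm}

In a van Kampen diagram, an \emph{arc} is a maximal path whose interior vertices have degree two.

\begin{thm}[Gruber \cite{Gru}, Gruber--Sisto \cite{GS}]\label{t:sc}
Suppose that $\Gamma$ satisfies $Gr'(1/6)$, and let $X$ be the Cayley graph of $G(\Gamma)$.
\begin{enumerate}[$(i)$]
\item Every label-preserving map from a component of $\Gamma$ to $X$ is an isometric embedding with convex image.
\item Every word representing the identity bounds a van Kampen diagram whose faces are labelled by simple closed paths of $\Gamma$, and whose interior arcs are pieces.
\end{enumerate}
\end{thm}

By $(ii)$ and Greendlinger's lemma, Dehn's algorithm applies. Consequently a word of length $r$ that represents the identity is a consequence of the defining relations of length less than $2r$.

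\begin{thm}[Willett \cite{Wil}, Ozawa \cite{Oza}]\label{t:nonexact}
Suppose that a Cayley graph of a finitely generated group $G$ contains isometric copies of finite connected graphs with all degrees at least $3$ and with girths tending to infinity. Then $G$ does not have property~A, and hence is not exact.
\end{thm}

\section{A Haagerup inequality for labelled expanders}\label{s:label}
Let $(B_n)$ be a sequence of the connected $6$-regular graphs of Lubotzky, Phillips and Sarnak \cite{LPS}. They form an expander family, and their girths $g_n$ satisfy $|V(B_n)|\le5^{3g_n/2}$. Put
\[ k_n=\lfloor g_n/100\rfloor . \]
After passing to a subsequence we have $2\le k_1<k_2<\cdots$, and $|V(B_n)|\le A^{k_n}$ for some constant $A\ge1$.

Orient the edges arbitrarily, and give each edge a \emph{first colour} from $\{1,\dots,11\}$ so that adjacent edges have different colours. We shall also give each edge a \emph{second colour} from $\{1,\dots,q\}$. The label of an edge is its pair of colours, so $|S|=11q$. The labelling is reduced however the second colours are chosen.

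\begin{propn}\label{p:label}
For some $q$, the second colours can be chosen with the following properties.
\begin{enumerate}[{\rm(P1)}]
\item Let $m\le n$ and let $T$ be a labelled tree with $k_m$ edges. If there are locally injective label-preserving maps $T\to B_m$ and $T\to B_n$, then $m=n$ and the two maps are equal.
\item Let $1\le\ell^2<g_n/100$, and let $\cW$ be a set of at most $6^{2\ell}$ reduced words of length $\ell$. Join two vertices of $B_n$ if they are the endpoints of a path with label in $\cW$. Then every component of the resulting graph has at most $6^{7\ell}$ vertices.
\end{enumerate}
\end{propn}

\begin{proof}
Put $Q=12A+6^{18}$ and fix $q\ge(6Q)^4$. Suppose that $B_1,\dots,B_{n-1}$ have been labelled, and choose the second colours of $B_n$ independently and uniformly. We define finitely many bad events, each with a positive integer \emph{weight}, so that:
\begin{itemize}
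\item an event of weight $s$ involves at most $s$ edges and has probability at most $q^{-s/4}$;
\item each edge is involved in at most $Q^s$ events of weight $s$.
\end{itemize}
Given this, assign the number $x_E=(4Q)^{-s}$ to each event $E$ of weight $s$. The product of $1-x_E$ over the events involving a fixed edge is at least $1-\sum_{s\ge1}4^{-s}=2/3$. Since $q^{-s/4}\le(4Q)^{-s}(2/3)^s$, the Lov\'asz local lemma \cite{AS} shows that some colouring avoids all bad events.

\emph{Events of the first kind.} Let $m\le n$ and $k=k_m$. Take a subtree $T\subseteq B_m$ with $k$ edges, and an embedding $\iota:T\to B_n$, other than the inclusion, which preserves orientations and first colours. The bad event is that $\iota$ also preserves second colours. Its weight is $s=2k$.

If $m<n$, the probability is $q^{-k}$. If $m=n$, then $\iota$ fixes no edge, since otherwise it would be the inclusion. The links from $e$ to $\iota(e)$ then form disjoint paths and cycles of length at least two, so they impose at least $k/2$ independent equalities. In both cases the probability is at most $q^{-s/4}$.

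Each tree is traversed by a walk of length $2k$, so there are at most $A^k6^{2k}$ choices of $T$. The map $\iota$ is determined by its value at one vertex. Hence a given edge is involved in at most $A^k6^{2k}(k+A^k)\le(12A)^s$ of these events.

\emph{Events of the second kind.} Let $\ell$ be as in (P2) and put $K=6^{2\ell}$. Call a set of vertices \emph{$r$-connected} if it becomes connected when points at distance at most $r$ are joined. Take $2K$ pairwise disjoint non-backtracking paths of length $\ell$ whose initial vertices form a $7\ell$-connected set. The bad event is that these paths carry at most $K$ different sequences of second colours. Its weight is $s=2K\ell$.

If the event occurs, we can select $K$ of the paths so that each of the others repeats the sequence on a selected one. So the probability is at most
\[ 4^KK^Kq^{-K\ell}\le12^sq^{-s/2}\le q^{-s/4}. \]
Balls of radius $r$ have at most $6^{r+1}$ vertices, and the set of initial vertices is traversed by $4K$ jumps of length at most $7\ell$. Hence a given edge is involved in at most
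\[ 6^{\ell+1}\,6^{(7\ell+1)4K}\,6^{2K\ell}\le6^{18s} \]
of these events. Within each kind the weight determines $m$ or $\ell$, so the two required bounds hold.

Now fix a colouring that avoids the bad events. The maps in (P1) are injective because $k_m<g_m\le g_n$, so (P1) holds.

For (P2), let $Z$ be a component with at least one edge. Among the initial vertices of the $\cW$-labelled paths belonging to $Z$, choose a maximal set $Z_1$ with mutual distances greater than $2\ell$. Every vertex of $Z$ is within $3\ell$ of $Z_1$, and so $Z_1$ is $7\ell$-connected. Paths of length $\ell$ from distinct points of $Z_1$ are disjoint. If $|Z_1|\ge2K$, a $7\ell$-connected subset of size $2K$ would therefore give a bad event. Thus $|Z|\le2K\cdot6^{3\ell+1}\le6^{7\ell}$.
\end{proof}

We fix this labelling for the rest of the paper. Let $\Theta$ be a finite labelled graph and $f$ a function on reduced words of length $\ell$. Define a matrix $\pi_\Theta(f)$ on $\ell^2(V(\Theta))$ by letting its $(u,v)$ entry be the sum of $f$ over the labels of the non-backtracking paths of length $\ell$ from $u$ to $v$.

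\begin{propn}\label{p:local}
Let $\Theta$ be a finite cover of $B_n$, with the labels pulled back. If $1\le\ell<g_n/2$ and $f\ge0$ is supported on reduced words of length $\ell$, then
\[ \norm{\pi_\Theta(f)}\le4(\ell+1)\norm{f}_2 . \]
\end{propn}

\begin{proof}
Each path of $B_n$ lifts to a bijection between two fibres. Replacing vectors by their fibrewise $\ell^2$-norms therefore shows that $\norm{\pi_\Theta(f)}\le\norm{\pi_{B_n}(f)}$. So we may take $\Theta=B_n$. Write $g=g_n$, $k=k_n$, $\pi=\pi_{B_n}$, and assume $\norm f_2=1$.

\emph{Case 1: $\ell^2\ge g/100$.} Form the labelled graph on $V(B_n)\times V(B_n)$ with an $s$-edge from $(u,u')$ to $(v,v')$ whenever $B_n$ has $s$-edges from $u$ to $v$ and from $u'$ to $v'$. The diagonal is one component. By (P1), applied to the two projections, every other component is a tree with at most $k$ vertices.

Let $\xi,\eta\ge0$ be unit vectors, and let $c_w$ be the sum of $\eta(u)\xi(v)$ over the paths from $u$ to $v$ with label $w$. Then $\langle\pi(f)\xi,\eta\rangle=\sum_wf(w)c_w$, and
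\[ \sum_wc_w^2=\sum\eta(u)\eta(u')\xi(v)\xi(v'), \]
where the right-hand sum is over the non-backtracking paths of length $\ell$ from $(u,u')$ to $(v,v')$. Two vertices are joined by at most one such path, since $\ell<g/2$. The diagonal thus contributes at most $\sum_{u,v}\eta(u)^2\xi(v)^2=1$. The other components give a block diagonal $0$--$1$ matrix with blocks of size at most $k$, and so contribute at most $k$. Hence $\norm{\pi(f)}\le\sqrt{k+1}\le\ell+1$.

\emph{Case 2: $\ell^2<g/100$.} Let $\cW=\{w:f(w)>6^{-\ell}\}$, so that $|\cW|\le6^{2\ell}$, and let $h=f\mathbf 1_\cW$. The row and column sums of $\pi(f-h)$ are at most $1$, so its norm is at most $1$. By (P2), the matrix $F=\pi(h)$ is block diagonal with blocks of size at most $6^{7\ell}$.

Put $r=7\ell$. A diagonal entry of $(FF^*)^r$ is a sum over closed paths of length $2r\ell<g$. These paths are null-homotopic, so their labels are trivial in the free group on $S$. Computing in that free group and using Theorem~\ref{t:Haa}, we get
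\[ (FF^*)^r(u,u)\le(h*h^*)^{*r}(1)\le(\ell+1)^{2r}. \]
Taking the trace of each block gives $\norm F^{2r}\le6^{7\ell}(\ell+1)^{2r}$. Therefore $\norm{\pi(f)}\le1+\sqrt6\,(\ell+1)$, which suffices.
\end{proof}

\section{Geodesic triangles}\label{s:tri}
Fix a set $I\subseteq\mathbb N$, and for each $n\in I$ a finite connected normal covering $\Theta_n\to B_n$. Let $\Gamma$ be the disjoint union of the $\Theta_n$, let $G=G(\Gamma)$, and let $X$ be its Cayley graph.

Suppose that a reduced word of length at least $\min(k_m,k_n)$ can be read in both $\Theta_m$ and $\Theta_n$. By (P1), $m=n$ and the two initial vertices differ by a deck transformation. So a piece on a simple closed path $\gamma$ has length less than $|\gamma|/100$, and Theorem~\ref{t:sc} applies.

\subsection*{Relators}
A \emph{relator} is the image $R$ of a label-preserving map $\Theta_n\to X$, where $n\in I$. We put $g(R)=g_n$ and $k(R)=k_n$. The argument just given, applied to trees, shows that two such maps whose images share a connected subgraph with $\min(k_m,k_n)$ edges differ by a deck transformation. This has three consequences.
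\begin{itemize}
\item The relator $R$ determines $n$ and a covering map $R\to B_n$.
\item The order of its stabilizer $G_R$ is at most the degree of $\Theta_n\to B_n$.
\item Since relators are convex, for distinct relators $R,R'$ we have:
\end{itemize}
\begin{equation}\label{eq:int}
R\cap R'\text{ is empty, or connected with fewer than }\min(k(R),k(R'))\text{ edges.}
\end{equation}
By convexity, a relator $R$ meets a geodesic $\sigma$ in a segment, if at all. We say that $R$ is \emph{long on} $\sigma$ if this segment has at least $g(R)/5$ edges.

A geodesic triangle is \emph{simple} if its corners are distinct and its boundary is a simple closed path. We always fill such a triangle with a diagram as in Theorem~\ref{t:sc}$(ii)$. This diagram is a disc. The boundary of each face $\Pi$ is a simple closed path, which maps into a relator $R(\Pi)$. We call $\Pi$ \emph{heavy on} a side if at least $|\partial\Pi|/5$ of its edges lie on that side. In that case $R(\Pi)$ is long on the side.

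\begin{lemma}\label{l:faces}
The diagram of a simple geodesic triangle has the following properties.
\begin{enumerate}[$(i)$]
\item Every face is heavy on at least two sides.
\item Suppose that a face $\Pi$ has edges on all three sides. Let $\sigma$ be a side, $p$ an endpoint of $\sigma$, and $u$ the vertex of $\partial\Pi\cap\sigma$ nearest to $p$. Then either $u=p$, or $u$ lies on a face that is heavy on both sides at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ At most half of the edges of a face lie on any one side, because the sides are geodesic. We claim that each face has at most nine interior arcs.

For the claim we may assume that there is more than one face. Let $e(\Pi)$ and $i(\Pi)$ count the exterior and interior arcs of $\Pi$. Then $i(\Pi)\ge e(\Pi)$. Euler's formula, after vertices of degree two are suppressed, gives
\[ \sum_\Pi\kappa(\Pi)\ge6,\qquad\text{where }\kappa(\Pi)=6-2e(\Pi)-i(\Pi). \]
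If $e(\Pi)\ge2$ then $\kappa(\Pi)\le0$. If $e(\Pi)=0$, or if $\Pi$ has one exterior arc and it lies in one side, then $i(\Pi)>50$ and $\kappa(\Pi)<0$. Every other face has a single exterior arc with a corner in its interior. There are at most three such faces, and each has $\kappa\le3$. Hence $\kappa(\Pi)\ge-3$ for every face, which proves the claim.

It follows that at least $91\%$ of the edges of $\Pi$ lie on the three sides. At most $50\%$ lie on any one side, so two sides each contain at least $20\%$.

$(ii)$ Suppose that $u\ne p$. Let $\Pi'\ne\Pi$ be the face containing the edge of $\sigma$ that leaves $u$ towards $p$. Draw a curve inside $\Pi$ from $u$ to the midpoint of an edge of $\Pi$ on the other side at $p$. This curve separates the interior of $\Pi'$ from the side opposite $p$. So $\Pi'$ has no edge on that side, and $(i)$ gives the result.
\end{proof}

An \emph{entry point} of a vertex $x$ in a relator $R$ is the first vertex in $R$ of some geodesic from $x$ to a vertex of $R$.

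\begin{lemma}\label{l:entry}
If $u,u'$ are entry points of $x$ in $R$, then $d(u,u')<k(R)$ and $d(u,u')\le d(x,u)/20$.
\end{lemma}

\begin{proof}
Assume $u\ne u'$. Let $\sigma,\sigma'$ be geodesics from $x$ that meet $R$ only at their final vertices $u,u'$. Shorten them to start at their last common vertex. Together with a geodesic $\tau\subseteq R$ from $u$ to $u'$, they form a simple triangle.

A face $\Pi$ heavy on $\tau$ would have $R(\Pi)=R$, by \eqref{eq:int}. It would also have an edge on $\sigma$ or $\sigma'$, which is impossible. So no face is heavy on $\tau$, and every face is heavy on both $\sigma$ and $\sigma'$.

Let $\Pi$ be the face containing the first edge of $\tau$. By Lemma~\ref{l:faces}$(ii)$ it contains $u'$ as well as $u$. The relator $R'=R(\Pi)$ differs from $R$, and $g(R')\le5d(x,u)$. Both estimates now follow from \eqref{eq:int}.
\end{proof}

\subsection*{Centres}
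Fix an integer $L\ge1$. For a geodesic $\sigma$ we define two sets.
\begin{itemize}
\item $\cR(\sigma)$ consists of the relators that are long on $\sigma$ and are within distance $4L$ of an endpoint of $\sigma$.
\item $\cH(\sigma)$ consists of the vertices within $4L$ of an endpoint of $\sigma$ that either lie on $\sigma$, or lie in two distinct members $R,R'$ of $\cR(\sigma)$ with $\min(g(R),g(R'))\le5L$.
\end{itemize}
Suppose that $R\in\cR(\sigma)$ is within $4L$ of the endpoint $p$. By Lemma~\ref{l:entry}, the geodesic $\sigma$, followed from $p$, enters $R$ within distance $5L$. By \eqref{eq:int}, two relators that are long on $\sigma$ cannot be entered at the same vertex. Also, each intersection used to define $\cH(\sigma)$ has at most $L$ vertices. Hence
\begin{equation}\label{eq:count}
|\cR(\sigma)|\le12L,\qquad|\cH(\sigma)|\le154L^3 .
\end{equation}

\begin{propn}\label{p:centre}
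Consider a geodesic triangle with a side of length at most $L$. Then one of the following holds.
\begin{enumerate}[{\rm(A)}]
\item Some vertex belongs to $\cH(\sigma)$ for all three sides $\sigma$.
\item Some relator $R$ with $g(R)\le5L$ belongs to $\cR(\sigma)$ for all three sides $\sigma$.
\item After a cyclic permutation the sides are $[a,b],[b,c],[c,a]$, and there are a relator $R\in\cR([b,c])\cap\cR([c,a])$ and vertices $u,v\in R\cap[a,b]$, in this order along $[a,b]$, such that
\[ u\in\cH([c,a]),\qquad v\in\cH([b,c]),\qquad1\le d(u,v)<g(R)/5 . \]
Moreover, $u$ and $v$ are within $4L$ of the same endpoint of $[a,b]$.
\end{enumerate}
\end{propn}

\begin{proof}
Let $\sigma_0$ be a side of length at most $L$. Call a vertex \emph{central} if it is within $4L$ of both ends of $\sigma_0$. Every side shares an endpoint with $\sigma_0$.

If the three sides have a common vertex then (A) holds. If a relator is long on all three sides then (B) holds. We assume that neither happens.

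For each corner $a$, let $a'$ be the vertex farthest from $a$ that lies on both sides at $a$. Then $a'$ strictly precedes $b'$ on $[a,b]$. Indeed, otherwise we would have both $d(b',c)=d(b',a')+d(a',c)$ and $d(a',c)=d(a',b')+d(b',c)$, so that $a'=b'$ would lie on all three sides. The same holds on the other sides. Thus subsegments of the sides form a simple triangle with corners $a',b',c'$, which we fill with a diagram. A face $\Pi$ heavy on $\sigma_0$ has $g(R(\Pi))\le|\partial\Pi|\le5L$, and its vertices are central.

Suppose first that no face has edges on all three sides. Each face is then heavy on exactly two sides, and we assign it to the corner where they meet. For a corner $p$, let $C_p$ be the union of $\{p\}$ and the closed faces assigned to $p$. These sets cover the diagram, and the side from $p$ to $p'$ lies in $C_p\cup C_{p'}$. By the Knaster--Kuratowski--Mazurkiewicz lemma, the three sets have a common vertex $m$.

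Let $\sigma$ be any side. Either $m$ lies on $\sigma$, or it lies on two faces that are both heavy on $\sigma$ and are, between them, heavy on all three sides. Taking $\sigma=\sigma_0$ shows that $m$ is central. In the second alternative the two relators are distinct, by our assumption, and one of them has $g\le5L$. So $m\in\cH(\sigma)$, and (A) holds.

Now suppose that a face $\Pi$ has edges on all three sides, and put $R=R(\Pi)$. There is a side $[a,b]$ on which $R$ is not long, and $\Pi$ is heavy on the other two. Let $u$ and $v$ be the first and last vertices of $\Pi$ on $[a,b]$. They are central, because either $\sigma_0=[a,b]$ or $\Pi$ is heavy on $\sigma_0$. Hence $R\in\cR([b,c])\cap\cR([c,a])$.

By Lemma~\ref{l:faces}$(ii)$, either $u\in[c,a]$, or $u$ lies on a face $\Pi'$ heavy on $[a,b]$ and $[c,a]$. In the latter case $R(\Pi')\ne R$, and one of $\Pi,\Pi'$ is heavy on $\sigma_0$. Either way $u\in\cH([c,a])$. Similarly $v\in\cH([b,c])$, so (C) holds.
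\end{proof}

\section{Rapid decay does not imply exactness}\label{s:RD}
\begin{thm}\label{t:RD}
There is a finitely generated group with rapid decay whose Cayley graph contains an isometric copy of an expander family. This group is not exact, and does not embed coarsely in Hilbert space.
\end{thm}

We prove an estimate for all the groups of Section~\ref{s:tri}, since it will be needed again. Let $\Delta(L)$ be the largest degree of a covering $\Theta_n\to B_n$ with $n\in I$ and $g_n\le5L$. If there is no such $n$, put $\Delta(L)=1$.

\begin{propn}\label{p:RD}
There is an absolute constant $C$ such that, for every integer $L\ge1$ and every $f$ supported in the ball of radius $L$ in $G$,
\[ \norm{\lambda(f)}\le C\,\Delta(L)^{1/2}L^7\,\norm f_2 . \]
\end{propn}

\begin{proof}
Order the letters, and let $\nf(x)$ be the lexicographically first geodesic word representing $x\in G$. Every subword of such a word is again of this form. Let $[a,b]$ be the geodesic from $a$ with label $\nf(a^{-1}b)$.

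Let $f_1,f_2,f_3\ge0$ be finitely supported, with one of them supported in the ball of radius $L$. It suffices to bound
\[ \Sigma=\sum_{xyz=1}f_1(x)f_2(y)f_3(z) \]
by $C\Delta(L)^{1/2}L^7\prod_i\norm{f_i}_2$. We regard $\Sigma$ as the sum of $f_1(a^{-1}b)f_2(b^{-1}c)f_3(c^{-1}a)$ over the $G$-orbits of triples $(a,b,c)$, and divide it according to Proposition~\ref{p:centre}.

We use the following rule for summing over orbits. Suppose that $G$ acts freely on a set $\Omega$, and that $\Omega\to Z$ is an equivariant map to a $G$-set with finite stabilizers. Then for invariant $\phi\ge0$,
\begin{equation}\label{eq:orbits}
\sum_{\omega\in G\backslash\Omega}\phi(\omega)=\sum_{z\in G\backslash Z}\frac1{|G_z|}\sum_{\omega\mapsto z}\phi(\omega).
\end{equation}

\emph{Triangles of types {\rm(A)} and {\rm(B)}.} Let $Z$ consist of the vertices and the relators with $g\le5L$. For $z\in Z$ put $F_i^z(a,b)=f_i(a^{-1}b)$ if $z\in\cH([a,b])\cup\cR([a,b])$, and $F_i^z(a,b)=0$ otherwise. By \eqref{eq:count} and \eqref{eq:orbits}, the Hilbert--Schmidt norms satisfy
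\[ \sum_{z\in G\backslash Z}|G_z|^{-1}\norm{F_i^z}_{HS}^2\le166L^3\norm{f_i}_2^2 . \]
In particular $\norm{F_1^z}_{HS}^2\le166L^3\Delta(L)\norm{f_1}_2^2$ for every $z$. By Cauchy--Schwarz, these triangles contribute at most
\[ \sum_{z\in G\backslash Z}|G_z|^{-1}\operatorname{tr}(F_1^zF_2^zF_3^z)\le\Delta(L)^{1/2}(166L^3)^{3/2}\prod_i\norm{f_i}_2 . \]

\emph{Triangles of type {\rm(C)}.} By cyclic symmetry, at the cost of a factor $3$, we may assume that no permutation is needed. Fix $\ell=d(u,v)\le4L$. Fix also one of the distances $d(a,u)$ and $d(v,b)$, choosing one that is at most $4L$. There are at most $40L^2$ ways of fixing these data.

The data determine at most one factorization $\nf(x)=\nf(\alpha)\,w\,\nf(\beta)$ with $|w|=\ell$ for each $x\in G$. Put $f_{\alpha,\beta}(w)=f_1(x)$ for this factorization, and $f_{\alpha,\beta}(w)=0$ in all other cases. Then
\begin{equation}\label{eq:split}
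\sum_{\alpha,\beta\in G}\norm{f_{\alpha,\beta}}_2^2\le\norm{f_1}_2^2 .
\end{equation}
For a relator $R$ and $c,\alpha,\beta\in G$, define functions on the vertices of $R$ as follows. Given $u$ and $v$, write $a=u\alpha^{-1}$ and $b=v\beta$, and set
\begin{align*}
\eta_{R,c,\alpha}(u)&=f_3(c^{-1}a)&&\text{if }R\in\cR([c,a])\text{ and }u\in\cH([c,a]),\\
\xi_{R,c,\beta}(v)&=f_2(b^{-1}c)&&\text{if }R\in\cR([b,c])\text{ and }v\in\cH([b,c]).
\end{align*}
Both functions are zero otherwise. By \eqref{eq:count} and \eqref{eq:orbits}, with $R$ running over orbit representatives,
\begin{equation}\label{eq:xi}
\sum_R|G_R|^{-1}\sum_{c,\beta}\norm{\xi_{R,c,\beta}}_2^2\le12L\cdot154L^3\,\norm{f_2}_2^2 .
\end{equation}
The same bound holds for $\eta$ and $f_3$.

The part of $[a,b]$ between $u$ and $v$ lies in $R$. So the triangles with the fixed data contribute at most
\[ \sum_{R:\;g(R)>5\ell}|G_R|^{-1}\sum_c\sum_{\alpha,\beta}\bigl\langle\pi_R(f_{\alpha,\beta})\,\xi_{R,c,\beta},\,\eta_{R,c,\alpha}\bigr\rangle . \]
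Apply Proposition~\ref{p:local} to each term. Then use Cauchy--Schwarz in $(\alpha,\beta)$ together with \eqref{eq:split}, and finally Cauchy--Schwarz in $(R,c)$ together with \eqref{eq:xi}. The result is at most
\[ 4(\ell+1)\cdot12\cdot154\,L^4\prod_i\norm{f_i}_2 . \]
Summing over the choices of data gives a bound of order $L^7$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:RD}]
Take $I=\mathbb N$ and $\Theta_n=B_n$. Then $\Delta(L)=1$ for all $L$, so $G$ has rapid decay. The graphs $B_n$ embed isometrically in $X$ by Theorem~\ref{t:sc}$(i)$. Hence $G$ is not exact, by Theorem~\ref{t:nonexact}. Since the $B_n$ are expanders, $G$ does not embed coarsely in Hilbert space.
\end{proof}

\section{The metric approximation property does not imply exactness}\label{s:MAP}
\begin{thm}\label{t:MAP}
There is a finitely generated non-exact group $G$ with finitely supported functions $\varphi_j$ such that $\norm{\varphi_j}_M\le1$ and $\varphi_j\to1$ pointwise. Consequently $(\varphi_j)$ is a multiplier-bounded approximate identity for $A(G)$, and both $C_r^*(G)$ and $A(G)$ have the metric approximation property.
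\end{thm}

From now on $\Theta_n\to B_n$ is the covering associated with the kernel of $\pi_1(B_n)\to H_1(B_n;\mathbb Z/2)$. Thus a closed path in $B_n$ lifts to a closed path exactly when it crosses every edge an even number of times. We write $G_I$ for the group defined by the graphs $\Theta_n$ with $n\in I$.

The proof has two steps. We first find the multipliers when $I$ is finite. We then show that a given multiplier almost keeps its norm when sufficiently large relators are added.

\subsection*{Finitely many relators}
Two edges of a relator $R$ are \emph{parallel in $R$} if they have the same image in $B_n$. Vertices of distinct parallel edges are at distance at least $g(R)-1$, since closed paths shorter than the girth lift to closed paths. A \emph{wall} is a class of the equivalence relation on the edges of $X$ generated by parallelism.

A closed path in a relator crosses every wall an even number of times. The same is therefore true of every closed path in $X$. For $x\in G_I$, let $\omega(x)$ be the finite set of walls crossed an odd number of times by a path from $1$ to $x$, and put $\psi(x)=|\omega(x)|$. Then
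\[ \psi(x^{-1}y)=\norm{\mathbf 1_{\omega(x)}-\mathbf 1_{\omega(y)}}_2^2 , \]
so $e^{-t\psi}$ is positive definite for $t>0$, by Schoenberg's theorem.

The next two lemmas are a version of the linear separation arguments of \cite{AO,Osa}. We include proofs in the form we need.

\begin{lemma}\label{l:return}
Let $e\ne e'$ be edges of a geodesic $\sigma$ that belong to the same wall. Then there is a relator $R$, containing $e$ and long on $\sigma$, for which one of the following holds:
\begin{enumerate}[$(i)$]
\item $e'$ is parallel to $e$ in $R$;
\item an endpoint of $\sigma\cap R$ is within $2k(R)$ of an edge parallel to $e$ in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a shortest chain $e=e_0,e_1,\dots,e_r=e'$ in which $e_{i-1}$ and $e_i$ are parallel in a relator $R_i$. Consecutive edges are distinct, and so are consecutive relators. Let $x$ be a vertex of $e'$. We show by downward induction that every entry point of $x$ in $R_i$ is within $2k(R_i)$ of $e_i$, and that $x\notin R_i$ when $i<r$.

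The case $i=r$ is clear. Assume the claim for $i+1$, and let $\gamma$ be a geodesic from $x$ to a vertex of $e_i\subseteq R_i\cap R_{i+1}$. It enters $R_{i+1}$ within $2k(R_{i+1})$ of $e_{i+1}$. So the terminal segment $\gamma\cap R_{i+1}$ has at least
\[ g(R_{i+1})-1-2k(R_{i+1})>k(R_{i+1}) \]
edges, and by \eqref{eq:int} it is not contained in $R_i$. The terminal segment $\gamma\cap R_i$ is therefore the shorter of the two. It omits $x$, and it has fewer than $k(R_i)$ edges. Lemma~\ref{l:entry} now gives the claim for $i$.

Put $R=R_1$, and let $y$ be the entry point in $R$ obtained by following $\sigma$ from $x$ to $e$. It is within $2k(R)$ of $e_1$, and hence at distance at least $g(R)/5$ from $e$. So $R$ is long on $\sigma$. If $r=1$ then $(i)$ holds. If $r>1$ then $x\notin R$, so $y$ is an endpoint of $\sigma\cap R$ and $(ii)$ holds.
\end{proof}

\begin{lemma}\label{l:linear}
Let $I$ be finite and non-empty, and let $\delta$ be the largest diameter of $\Theta_n$ for $n\in I$. Then $\psi(x)\ge|x|/(2\delta)$ for all $x\in G_I$.
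\end{lemma}

\begin{proof}
Let $\sigma$ be a geodesic from $1$ to $x$. If an edge of $\sigma$ lies in no relator that is long on $\sigma$, then its wall meets $\sigma$ only in that edge, by Lemma~\ref{l:return}. So this wall belongs to $\omega(x)$.

Now let $R$ be long on $\sigma$, with $\sigma\cap R$ running from $u$ to $v$, and put $k=k(R)$. We shall find a wall in $\omega(x)$ that meets $\sigma$ only inside $R$. Denote images in $B_n$ by a bar. Let $z$ be the set of edges of $B_n$ crossed an odd number of times by the image of $\sigma\cap R$. Its boundary modulo $2$ is $\bar u+\bar v$.

Suppose that every edge of $z$ has a vertex within $2k$ of $\bar u$ or $\bar v$. Since $z$ contains a path from $\bar u$ to $\bar v$, we get $d(\bar u,\bar v)\le4k+2$. Then $z$ lies in the ball of radius $6k+3$ about $\bar u$, which is a tree. So $z$ is the geodesic from $\bar u$ to $\bar v$. Its lift starting at $u$ ends at $v$, whence $d(u,v)\le4k+2<g(R)/5$. This is a contradiction.

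Thus $\sigma\cap R$ has an edge $e$ with $\bar e\in z$, such that $\bar e$ is at distance greater than $2k$ from both $\bar u$ and $\bar v$. No other relator $R'$ that is long on $\sigma$ contains $e$. Indeed, by \eqref{eq:int} the segment $\sigma\cap R'$ is not contained in $R$. If it contained $e$, it would therefore extend from $e$ to $u$ or to $v$, contradicting \eqref{eq:int}.

Alternative $(ii)$ of Lemma~\ref{l:return} is excluded by the choice of $e$. So the wall of $e$ meets $\sigma$ exactly in the edges parallel to $e$ in $R$. Their number is odd, as required.

We have now associated a wall in $\omega(x)$ with every edge of $\sigma$. The given edge, and all edges of that wall on $\sigma$, lie in a common segment of length at most $\delta$. Hence each wall is used at most $2\delta$ times.
\end{proof}

The following deduction is the one used in \cite{Haa,BN}.

\begin{propn}\label{p:finite}
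If $I$ is finite and non-empty, then the constant function $1$ on $G_I$ is a pointwise limit of finitely supported functions of multiplier norm at most one.
\end{propn}

\begin{proof}
Let $\varphi_{t,r}$ be the restriction of $e^{-t\psi}$ to the ball of radius $r$, extended by zero. The function $\Delta$ is bounded because $I$ is finite. Apply Proposition~\ref{p:RD} on each sphere, together with Lemma~\ref{l:linear} and the inequality $\norm f_2\le\norm{\lambda(f)}$. This gives a constant $C_I$ such that
\[ \norm{e^{-t\psi}-\varphi_{t,r}}_M\le C_I\sum_{L>r}L^7e^{-tL/(2\delta)} . \]
For fixed $t$ the right-hand side tends to zero as $r\to\infty$. Since $\norm{e^{-t\psi}}_M=1$, it remains to normalize and to let $t\to0$.
\end{proof}

\subsection*{Adding further relators}
Uniform rapid decay estimates are a known way to obtain convergence of reduced norms; see, for example, \cite{AGKP}. We use them to control multiplier norms as well.

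\begin{propn}\label{p:transfer}
Let $I$ be finite, let $\varphi$ be a finitely supported function on $G_I$, and let $\varepsilon>0$. There is $N$ with the following property. Whenever $J\supseteq I$ and $J\setminus I\subseteq[N,\infty)$, the quotient map $G_I\to G_J$ is injective on the support of $\varphi$, and the push-forward of $\varphi$ has multiplier norm at most $\norm\varphi_M+\varepsilon$.
\end{propn}

\begin{proof}
Consider any sequence of sets $J_i\supseteq I$ such that $J_i\setminus I\subseteq[i,\infty)$. Write $H=G_I$ and $H_i=G_{J_i}$. Let $\theta_i$ denote the quotient map $H\to H_i$, and also its linear extension to the group algebras. By the consequence of Dehn's algorithm noted after Theorem~\ref{t:sc}, $\theta_i$ is injective on any given finite set once $i$ is large. It suffices to show that $\limsup_i\norm{\theta_i\varphi}_M\le\norm\varphi_M$.

We first claim that, for finitely supported $f$ on $H$,
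\begin{equation}\label{eq:strong}
\limsup_i\norm{\lambda_{H_i}(\theta_if)}\le\norm{\lambda_H(f)} .
\end{equation}
Let $f$ be supported in the ball of radius $r\ge1$. Fix $m$, and put $h=(f^**f)^{*m}$ and $L=2mr$. For large $i$, the map $\theta_i$ is injective on the ball of radius $L$. Also, the quantity $\Delta(L)$ for $H_i$ then involves only indices from $I$. So Proposition~\ref{p:RD} gives, with $C_I$ independent of $m$,
\[ \norm{\lambda_{H_i}(\theta_if)}^{2m}=\norm{\lambda_{H_i}(\theta_ih)}\le C_IL^7\norm h_2\le C_I(2mr)^7\norm{\lambda_H(f)}^{2m}. \]
Take $2m$-th roots, let $i\to\infty$, and then let $m\to\infty$. This proves \eqref{eq:strong}.

Now let $T_i$ be finitely supported functions on $H_i$ with $\norm{\lambda_{H_i}(T_i)}\le1$. The functions $t_i=T_i\circ\theta_i$ on $H$ are bounded by $1$, so along a subsequence they converge pointwise to a function $t$. For finitely supported $\xi,\eta$ on $H$,
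\[ |\langle t*\xi,\eta\rangle|=\lim_i|\langle T_i*\theta_i\xi,\theta_i\eta\rangle|\le\norm\xi_2\norm\eta_2 . \]
Thus convolution by $t$ is a contraction in $VN(H)$, and so $\norm{\lambda_H(\varphi t)}\le\norm\varphi_M$.

We have $(\theta_i\varphi)T_i=\theta_i(\varphi t_i)$, and $\varphi t_i\to\varphi t$ in $\ell^1(H)$. By \eqref{eq:strong}, along our subsequence,
\[ \limsup_i\norm{\lambda_{H_i}\bigl((\theta_i\varphi)T_i\bigr)}\le\norm\varphi_M . \]
The $T_i$ were arbitrary, and the same argument applies to every subsequence. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:MAP}]
We choose integers $n_1<n_2<\cdots$ inductively, starting with $n_1=1$. Given $I_j=\{n_1,\dots,n_j\}$, use Proposition~\ref{p:finite} to find a finitely supported function $\chi_j$ on $G_{I_j}$ with $\norm{\chi_j}_M\le1$, and with $|\chi_j-1|<1/j$ on the ball of radius $j$. Choose $n_{j+1}>n_j$ larger than the number $N$ that Proposition~\ref{p:transfer} supplies for $I_j$, $\chi_j$ and $\varepsilon=1/j$.

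Let $J=\{n_1,n_2,\dots\}$ and $G=G_J$. The push-forward $\chi_j'$ of $\chi_j$ to $G$ has multiplier norm at most $1+1/j$. It is within $1/j$ of $1$ on the ball of radius $j$, because the quotient map is injective on the support of $\chi_j$. So $\varphi_j=(1+1/j)^{-1}\chi_j'$ has the required properties.

Finitely supported functions are dense in both $A(G)$ and $C_r^*(G)$. Hence multiplication by $\varphi_j$ defines finite rank contractions on these spaces which converge pointwise to the identity.

Finally, the graphs $\Theta_n$ with $n\in J$ are finite and $6$-regular, their girths tend to infinity, and they embed isometrically in the Cayley graph of $G$. By Theorem~\ref{t:nonexact}, $G$ is not exact.
\end{proof}

\begin{remstar}
The factor $\Delta(L)^{1/2}$ in Proposition~\ref{p:RD} cannot simply be dropped, and the group of Theorem~\ref{t:MAP} does not have rapid decay. Indeed, for $n\in J$ the deck group of $\Theta_n\to B_n$ is a finite subgroup of $G$ containing at least $|V(B_n)|$ elements of length $O(\log|V(B_n)|)$. The sum of these elements has operator norm equal to the square of its $\ell^2$-norm. This is why Proposition~\ref{p:transfer} uses the estimate only below the scale of the added relators.
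\end{remstar}

\appendix
\section{Implications}
For a finitely generated group, write MBAI for the existence of a multiplier-bounded approximate identity in the Fourier algebra. Write MAP for the metric approximation property of the reduced $C^*$-algebra, and AP for the approximation property of Haagerup and Kraus. The known implications
\[ \text{MBAI}\;\Longleftarrow\;\text{weakly amenable}\;\Longrightarrow\;\text{AP}\;\Longrightarrow\;\text{exact} \]
are discussed in \cite{HK,Ver}. Theorems~\ref{t:RD} and~\ref{t:MAP} show that
\[ \text{rapid decay}\;\not\Longrightarrow\;\text{exact},\qquad\text{MBAI}+\text{MAP}\;\not\Longrightarrow\;\text{exact}. \]

\end{document}
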